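\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}
\numberwithin{equation}{section}

\newcommand{\dd}{\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}

\title[Octopus inequality \& non-gradient hydrodynamics]{The hydrodynamic limit for non-gradient exclusion processes on a general graph}
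\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the fluctuation-dissipation equation, the central step of Varadhan's non-gradient method, for the exclusion process with speed change on any large connected graph of bounded degree. The proof rests on the octopus inequality of Caputo, Liggett, and Richthammer, and uses neither translations nor a spectral gap estimate. We deduce that whenever the random walks on a sequence of such graphs converge to a diffusion, in the sense of compact convergence of Dirichlet forms, the process has a deterministic hydrodynamic limit along subsequences. On the Sierpinski gasket and on supercritical percolation clusters the whole sequence converges, and the limit solves a nonlinear diffusion equation with a real-analytic coefficient.
\end{abstract}

\maketitle

\section{Introduction and main results}

The exclusion process with speed change is the basic example of a non-gradient lattice gas; see \cite{Spohn} for the physical background, \cite[Chapter 7]{KL} for the non-gradient method, and \cite{FUY,FGW} for the hydrodynamic limit on the Euclidean lattice. In this paper we study the process on a graph which need not have any symmetry. Let $G=(V,E)$ be a finite connected simple graph with degrees at most $\Lambda$, and let $B(x,\ell)$ denote its closed balls. Give each edge an arbitrary orientation $b=(b^-,b^+)$, and put $\dd\phi(b)=\phi(b^+)-\phi(b^-)$ for $\phi:V\to\R$. The process is the Markov chain on $\{0,1\}^V$ generated by
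\begin{equation}\label{eq:gen}
\cL f=\sum_{b\in E}c_b\,\nabla_b f,\qquad (\nabla_{xy}f)(\eta)=f(\eta^{xy})-f(\eta),
\end{equation}
where $\eta^{xy}$ is $\eta$ with the values at $x$ and $y$ exchanged. The rate $c_b(\eta)$ takes values in $[\kappa,1]$, with $\kappa>0$, and depends only on the sites other than $b^\pm$ which lie within distance $r$ of $b$. Nothing else is assumed, and the rule may change from edge to edge. In words, a particle jumps to an empty neighbor at a rate influenced by the particles around it. Constants may depend on $(\Lambda,r,\kappa)$ throughout, but never on the graph.

The process conserves the number of particles, and is reversible for each product Bernoulli measure $\nu_\alpha$, $\alpha\in[0,1]$. We write $\mu[f]=\int f\,d\mu$. A \emph{form} is a family $\omega=(\omega_b)_{b\in E}$ of functions of $\eta$ such that $\omega_b$ does not depend on $\eta(b^\pm)$. Vectors $\xi\in\R^E$ are regarded as constant forms, and $\|\cdot\|$ is the Euclidean norm on $\R^E$. Define
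\[
\partial_b f=f|_{\eta(b^-)=0,\,\eta(b^+)=1}-f|_{\eta(b^-)=1,\,\eta(b^+)=0},
\qquad
\partial^*\omega=\sum_{b\in E}\omega_b\,\dd\eta(b).
\]
Then $\cL=-\partial^*c\,\partial$, and $-\partial^*(c\xi)$ is the instantaneous current tested against $\xi$. The \emph{effective conductance} at density $\alpha$ is the symmetric matrix $\Sigma_\alpha$ on $\R^E$ given by
\begin{equation}\label{eq:Sigma}
\langle\xi,\Sigma_\alpha\xi\rangle=\min\Big\{\sum_{b\in E}\nu_\alpha\big[c_b(\xi_b+\partial_b g)^2\big]\ \Big|\ \nu_\alpha[\partial_b g]=0\text{ for all }b\in E\Big\}.
\end{equation}
Jensen's inequality and the choice $g=0$ give $\kappa\le\Sigma_\alpha\le1$.

Our first result is a \emph{fluctuation-dissipation equation} which holds uniformly over all graphs.

\begin{theorem}\label{thm:FD}
For every $\alpha\in[0,1]$ and $\eps>0$ there is $\ell=\ell(\alpha,\eps,\Lambda,r,\kappa)$ with the following property. If $|V|\ge\ell$, there are linear maps which assign to $\xi\in\R^E$ a vector $S\xi\in\R^E$, a function $g_\xi$, and a form $\psi_\xi$, such that in every configuration
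\begin{equation}\label{eq:FD}
\partial^*(c\xi)=\partial^*(S\xi)+\cL g_\xi+\partial^*\psi_\xi,
\end{equation}
and
\[
\|S-\Sigma_\alpha\|_{\rm op}\le\eps,\qquad \nu_\alpha\big[\|\psi_\xi\|^2\big]\le\eps^2\|\xi\|^2 .
\]
These maps are local. If $\xi$ is the indicator of an edge $b$, then $S\xi$ and $\psi_\xi$ are supported on the edges of $B(b^-,\ell)$; $g_\xi$ and the components of $\psi_\xi$ depend only on the sites of this ball and are bounded by $\ell$; and $S\xi$ is determined by the graph and the rates in this ball.
\end{theorem}

Theorem \ref{thm:FD} says that, up to a time derivative and an error which is small at density $\alpha$, the current is a linear function of the density gradient. In this way the many-particle problem is reduced to a one-particle problem for the energy $\langle\dd\phi,\Sigma_\alpha\dd\phi\rangle$. Locality is the substance of the theorem, since it allows \eqref{eq:FD} to be used far from equilibrium.

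\subsection{Comparison with the conventional argument}

On $\Z^d$ the analog of \eqref{eq:FD} goes back to Varadhan \cite{Varadhan} and Quastel \cite{Quastel92}. For the process \eqref{eq:gen} it is due to Funaki, Uchiyama, and Yau \cite{FUY}, and for mixing Gibbs measures to Varadhan and Yau \cite{VY}. The proof classifies the shift-invariant closed forms. One integrates such a form in a box of side $\ell$, averages the primitive over translations, and controls the boundary terms by balancing a spectral gap of order $\ell^{-2}$ against a surface-to-volume ratio of order $\ell^{-1}$. The method has been extended to stationary site disorder \cite{FM,Quastel06}. Bannai and Sasada \cite{BS1,BS2} have given it a geometric formulation in terms of the configuration graph, and have carried its algebraic part over to crystal lattices. Funaki, Gu, and Wang \cite{FGW} replace the classification by a quantitative renormalization on $\Z^d$, which also allows bond disorder. All of these works use a group of translations.

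On a fractal graph such as the Sierpinski gasket ($SG$) there is no such group, and the spectral gap is not of order $\ell^{-2}$. Moreover the energy of a function is singular with respect to the volume \cite{Kusuoka}, so it is not enough to have local equilibrium at most sites. Chen \cite{Chen} showed that the octopus inequality of \cite{CLR} yields a moving particle lemma on every weighted graph, and proposed as a long-term goal the hydrodynamic limit of interacting particle systems on strongly recurrent graphs. On $SG$, limits are known for the zero-range process \cite{Jara}, for simple exclusion with reservoirs \cite{CG}, and for simple exclusion with a Glauber part \cite{vMT}. On percolation clusters they are known for simple exclusion and the zero-range process \cite{Fag08,Fag10}. In each of these models the current is a gradient. We know of no earlier hydrodynamic limit for \eqref{eq:gen} with general rates on a fractal or on a percolation cluster.

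Our proof draws a second consequence from the octopus inequality, namely a Bochner inequality for the exclusion process on any graph (Lemma \ref{lem:bochner}). It plays the role of the $H^2$ estimate which \cite{FGW} obtain on $\Z^d$ by lifting to independent particles. It also makes the classification of closed forms unnecessary.

\subsection{Application to hydrodynamic limits}

Let $G_N=(V_N,E_N)$ be graphs with rates as above, with $(\Lambda,r,\kappa)$ fixed and $|V_N|\to\infty$, and let $T_N\to\infty$ be a time scale. Suppose that each $V_N$ is mapped into a compact metric space $K$, so that functions on $K$ can be evaluated on $V_N$. Let $m_N$ be the uniform probability measure on $V_N$, and suppose that $m_N$ converges weakly to a measure $m$ with support $K$. Put
\[
\langle\xi,\xi'\rangle_N=\frac{T_N}{|V_N|}\sum_{b\in E_N}\xi_b\xi'_b,\qquad
\cE_N(\phi)=\|\dd\phi\|_N^2,\qquad
\cE_N^\alpha(\phi)=\langle\dd\phi,\Sigma_\alpha\dd\phi\rangle_N .
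\]
We write $u_N\to u$ if $\|u_N-h\|_{L^2(m_N)}\to\|u-h\|_{L^2(m)}$ for all $h\in C(K)$. Quadratic forms $\cE_N$ are said to \emph{$\Gamma$-converge} to $\cE$ if $u_N\to u$ implies $\liminf\cE_N(u_N)\ge\cE(u)$, and every $u$ has a \emph{recovery sequence} $u_N\to u$ with $\cE_N(u_N)\to\cE(u)$. Our hypothesis concerns only the simple random walk.

\begin{assumption}\label{ass}
The energies $\cE_N$ $\Gamma$-converge to a regular, strongly local Dirichlet form $(\cE,\cF)$ on $L^2(m)$. Every uniformly bounded sequence $u_N$ with $\sup_N\cE_N(u_N)<\infty$ is relatively compact.
\end{assumption}

\begin{theorem}\label{thm:hydro}
Suppose that Assumption \ref{ass} holds.
\begin{enumerate}
\item[(a)] Every subsequence has a further subsequence along which $\cE_N^\alpha$ $\Gamma$-converges for all $\alpha\in[0,1]$. The limits $\cE^\alpha$ are regular, strongly local Dirichlet forms with $\kappa\cE\le\cE^\alpha\le\cE$, and $\alpha\mapsto\cE^\alpha(\phi)$ is real-analytic on $[0,1]$ for each $\phi\in\cF$.
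\item[(b)] Fix any subsequence along which all the $\cE_N^\alpha$ converge. Let $(\eta_t)$ have generator $T_N\cL$, and suppose that $m_N[\eta_0\phi]\to m[\rho_0\phi]$ in probability for all $\phi\in C(K)$, where $\rho_0:K\to[0,1]$ is measurable. Then for all $t\ge0$ and $\phi\in C(K)$,
\[
m_N[\eta_t\phi]\to m[\rho_t\phi]\quad\text{in probability},
\]
where $(\rho_t)$ is the unique $[0,1]$-valued solution, with $\int_0^t\cE(\rho_s)\,ds<\infty$ for all $t$, of
\begin{equation}\label{eq:PDE}
m[\rho_t\phi]=m[\rho_0\phi]-\int_0^t\cA(\rho_s,\phi)\,ds\quad(\phi\in\cF),\qquad
\cA(\rho,\phi)=\int_K\Gamma^{\rho(x)}(\rho,\phi)(dx).
\end{equation}
\end{enumerate}
\end{theorem}

Here $\Gamma^\alpha$ is the energy measure of $\cE^\alpha$, and the last integral is defined at the end of \S\ref{sec:network}. If $\cE^\alpha=D(\alpha)\cE$, then $\cA(\rho,\phi)=\cE(\Phi(\rho),\phi)$ with $\Phi'=D$. Subsequences cannot be avoided in this generality, because the rates on different $G_N$ are unrelated.

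The next proposition covers graphs with two-sided bounds on the effective resistance $R_{\rm eff}$. Such bounds are characteristic of the strongly recurrent graphs of \cite{BCK}, which include the planar Sierpinski carpet.

\begin{proposition}\label{prop:res}
Suppose that $R_N\to\infty$ and that, uniformly in $x,y\in V_N$,
\[
C^{-1}\dist_K(x,y)-o(1)\le R_{\rm eff}(x,y)/R_N\le C\dist_K(x,y)+o(1).
\]
Then every subsequence has a further subsequence which satisfies Assumption \ref{ass} with $T_N=|V_N|R_N$.
\end{proposition}

In two basic examples we identify the limit completely. Draw $G_N$ in Euclidean space with edges of unit length. Call the rates \emph{homogeneous} if $c_b$ is determined by the translation class of $b$ together with its $r$-neighborhood in $G_N$, through a rule which does not depend on $N$. An example is $c_b=(1+\#\{\text{particles adjacent to }b\})^{-1}$. No invariance under rotations or reflections is required.

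\begin{theorem}\label{thm:examples}
For homogeneous rates, the conclusion of Theorem \ref{thm:hydro}(b) holds along the whole sequence in the following cases.
\begin{enumerate}
\item[(a)] $G_N$ is the level-$N$ graph of $K=SG$, and $T_N=5^N$. The limit equation is
\[
\partial_t\rho=\Delta\Phi(\rho),
\]
where $\Delta$ is the Neumann Laplacian associated with $\cE=\lim\cE_N$, and $\Phi':[0,1]\to[\kappa,1]$ is real-analytic.
\item[(b)] $G_N$ is the largest component of $\cC\cap[-N,N]^d$, for almost every realization of the infinite cluster $\cC$ of supercritical Bernoulli bond percolation on $\Z^d$, $d\ge2$. It is mapped into $K=[-1,1]^d$ by $x\mapsto x/N$, and $T_N=N^2$. The limit equation is
\[
\partial_t\rho=\operatorname{div}\big(D(\rho)\operatorname{grad}\rho\big)
\]
with no-flux boundary condition, where the matrix $D$ is deterministic, positive definite, and real-analytic on $[0,1]$.
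\end{enumerate}
\end{theorem}

Two questions are left open. We do not show that subsequences are unnecessary on the Sierpinski carpet. Also, the proof of Theorem \ref{thm:FD} uses the product structure of $\nu_\alpha$, and does not cover dynamics which are reversible for interacting Gibbs measures.

The paper proceeds as follows. In \S\ref{sec:octopus} we derive from the octopus inequality an averaged moving particle lemma and the Bochner inequality. In \S\ref{sec:FD} we prove Theorem \ref{thm:FD}. In \S\ref{sec:network} we study the one-particle energies $\cE_N^\alpha$ and prove Theorem \ref{thm:hydro}(a). In \S\ref{sec:hydro} we return to the particle system and prove Theorem \ref{thm:hydro}(b). Proposition \ref{prop:res} and Theorem \ref{thm:examples} are proved in \S\ref{sec:examples}.

\section{Network reduction and the octopus inequality}\label{sec:octopus}

For $f:\{0,1\}^V\to\R$ put $U(x,y)=\sum_\eta(\nabla_{xy}f)(\eta)^2$.

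\begin{proposition}[Octopus inequality {\cite[Theorem 2.3]{CLR}}]\label{prop:octopus}
For every $x\in V$ and every probability vector $p$ on $V$,
\begin{equation}\label{eq:octopus}
\frac12\sum_{y,z}p_yp_z\,U(y,z)\le\sum_yp_y\,U(x,y).
\end{equation}
\end{proposition}

In \cite{CLR} this is stated for functions of permutations and for $p_x=0$. It passes to the exclusion process by projection. If $p=a\delta_x+(1-a)p'$ with $p'_x=0$, the inequality for $p'$ bounds the left side by $[a(1-a)+(1-a)^2]\sum_yp'_yU(x,y)$, which is the right side.

The first consequence is a variant of Chen's moving particle lemma, proved by his method of network reduction \cite{Chen}.

\begin{lemma}\label{lem:MPL}
Let $s>0$ and $k_s=(1+s\,\dd^*\dd)^{-1}$. Then $\sum_{x,y}k_s(x,y)U(x,y)\le2s\sum_{b\in E}U(b^-,b^+)$.
\end{lemma}

\begin{proof}
Give each edge of $G$ conductance $s$, and join each $x$ to a new vertex $x^*$ with conductance $1$. Extend $U$ by treating $x^*$ as $x$. Now remove the vertices of $V$ one at a time by the star-mesh transformation. By \eqref{eq:octopus}, the sum over edges of conductance times $U$ does not increase. The Laplacian of the final network is the Schur complement $1-k_s$, so the conductance between $x^*$ and $y^*$ is $k_s(x,y)$.
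\end{proof}

For the second consequence, let $X$ be the \emph{configuration graph}. Its vertices are the subsets of $V$. For each $b\in E$ and $A\subset V\setminus b$ it has an edge $(b,A)$ from $A\cup\{b^-\}$ to $A\cup\{b^+\}$. Its components are the \emph{levels} $X_k$, formed by the sets of size $k$, and $X_1=G$. We write $\dd$ for the gradient on $X$, and $\dd_b$ for its part on the edges $(b,\cdot)$. Functions on the edges of $X$ are called \emph{flows}, and those in the range of $\dd$ are \emph{exact}. In this section, norms and adjoints refer to counting measures on $X$.

Two disjoint edges $b,e$ of $G$ and a set $A$ disjoint from both span a square in $X$. Given a flow $\omega$, attach to this square the numbers
\[
s=\omega(b,A\cup\{e^+\})-\omega(b,A\cup\{e^-\}),\qquad
s'=\omega(e,A\cup\{b^+\})-\omega(e,A\cup\{b^-\}).
\]
For $x\in V$, let $\omega^x$ be the restriction of $\omega$ to the edges $(b,A)$ with $x\in b$. Let $t_x(\omega)$ be the distance from $\omega^x$ to the restrictions of exact flows. Define a symmetric operator $\square$ on flows by
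\[
\langle\omega,\square\omega\rangle=\|\dd^*\omega\|^2+\sum_{\rm squares}(s-s')^2+\sum_{x\in V}t_x(\omega)^2 .
\]
The last two sums vanish on exact flows, so $\square\,\dd=\dd\dd^*\dd$. Also $\square$ preserves each level.

\begin{lemma}[Bochner inequality]\label{lem:bochner}
For every flow $\omega$,
\[
\sum_{\rm squares}(s^2+s'^2)\le\langle\omega,\square\omega\rangle+C\|\omega\|\,\langle\omega,\square\omega\rangle^{1/2}.
\]
\end{lemma}

\begin{proof}
Expand the square of $\dd^*\omega=\sum_b\dd_b^*\omega$. For disjoint $b$ and $e$, the product $\langle\dd_b^*\omega,\dd_e^*\omega\rangle$ is the sum of $ss'$ over the squares which they span. Hence
\begin{equation}\label{eq:expand}
\|\dd^*\omega\|^2=\sum_{\rm squares}2ss'+\sum_xq_x(\omega),\qquad
q_x(\omega)=\Big\|\sum_{b\ni x}\dd_b^*\omega\Big\|^2-\frac12\sum_{b\ni x}\|\dd_b^*\omega\|^2 .
\end{equation}
Suppose first that $\omega=\dd f$, so that $\dd_b^*\omega=-\nabla_bf$. Among three sites two have the same occupation, so antisymmetrization over three distinct sites $x,y,z$ annihilates $f$. This says that $\nabla_{xy}\nabla_{xz}+\nabla_{xz}\nabla_{xy}=\nabla_{yz}-\nabla_{xy}-\nabla_{xz}$. Since $U(x,y)=-2\langle f,\nabla_{xy}f\rangle$, we obtain
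\[
2q_x(\dd f)=\deg(x)\sum_{y\sim x}U(x,y)-\frac12\sum_{y,z\sim x}U(y,z).
\]
This is nonnegative by \eqref{eq:octopus}, with $p$ uniform on the neighbors of $x$.

In general $q_x$ is a quadratic form in $\omega^x$ of norm at most $C$. Comparing $\omega^x$ with its projection on the restrictions of exact flows gives $q_x(\omega)\ge-C\|\omega^x\|\,t_x(\omega)$. Insert this in \eqref{eq:expand}, and use $2ss'=s^2+s'^2-(s-s')^2$ and $\sum_x\|\omega^x\|^2=2\|\omega\|^2$.
\end{proof}

Let $\Pi$ be the orthogonal projection onto the exact flows supported on the levels $k\ge2$. We now approximate $\Pi$ by two local operators, of which one produces exact flows and the other preserves the divergence. Say that a flow has \emph{width} $w$ if it is supported on pairs $(b,A)$ with $A\subset B(b^-,w)$. Call an operator \emph{local} if the image of the indicator of $(b,A)$ is bounded, involves only sites within a bounded distance of $b\cup A$, and is determined by that part of $G$. The bounds must not depend on $G$.

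\begin{lemma}\label{lem:hodge}
Suppose that $G$ remains connected after the removal of any two vertices. Given $w$ and $\eps>0$, there are local operators $Y$, from flows to functions on the levels $k\geq 2$, and $Z$, from flows to flows, with the following property. If $|V|\ge C(w,\eps)$, then every flow $\omega$ of width $w$ on the levels $k\ge2$ satisfies
\[
\|\dd Y\omega-\Pi\omega\|\le\eps\|\omega\|,\qquad
\|Z\omega-\Pi\omega\|\le\eps\|\omega\|,\qquad
\dd^*Z\omega=\dd^*\omega .
\]
\end{lemma}

\begin{proof}
Flows of width $w$ live on levels $k\le k_0(w)$, so we work on the levels $2\le k\le k_0$. There $\square$ is local and $0\le\square\le\lambda$ for a constant $\lambda(w)$. Put $P=1-\square/\lambda$, and let $W$ be the coordinate projection onto the flows of width $w$.

On any connected graph with at least $M$ vertices, every function $h$ satisfies
\begin{equation}\label{eq:point}
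h(x)^2\le\frac2M\sum h^2+2M\sum(\dd h)^2 .
\end{equation}
To see this, compare $h(x)$ with the smallest value of $|h|$ on a connected set of $M$ vertices containing $x$. For fixed $b$, the map $A\mapsto\omega(b,A)$, $|A|=k-1$, is a function on level $k-1$ of the configuration graph of $G\setminus\{b^-,b^+\}$. This level is connected, and it has at least $|V|-2$ vertices because $1\le k-1\le|V|-3$. The Dirichlet energies of these functions add up to $\sum(s^2+s'^2)$. Apply \eqref{eq:point} to each of the boundedly many $A\subset B(b^-,w)$, and sum over $b$:
\[
\|W\omega\|^2\le C(w)\Big(M^{-1}\|\omega\|^2+M\sum_{\rm squares}(s^2+s'^2)\Big),\qquad M\le|V|-2 .
\]
By the spectral theorem, $\langle P^n\omega,\square P^n\omega\rangle\le\lambda n^{-1}\|\omega\|^2$. Lemma \ref{lem:bochner} therefore gives
\[
\|P^nW\|_{\rm op}^2=\|WP^n\|_{\rm op}^2\le C(w)\big(M^{-1}+Mn^{-1/2}\big).
\]
Choose $M$, and then $n$, so that this is at most $\eps^2$.

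The operator $\square$ commutes with $\Pi$, and $\Pi\square=\dd\dd^*$. Hence
\[
\Pi(1-P^n)=1-(1-\dd\dd^*/\lambda)^n=\dd Y,\qquad Y:=\lambda^{-1}\dd^*\sum_{j<n}(1-\dd\dd^*/\lambda)^j .
\]
Put $Z=\dd Y+P^n=\Pi+(1-\Pi)P^n$. Both $Y$ and $Z$ are local, and the two estimates follow from $\|P^n\omega\|\le\eps\|\omega\|$. Finally $\dd^*Z=\dd^*$, since $\dd^*\Pi=\dd^*$.
\end{proof}

\section{Fluctuation-dissipation equation for the exclusion process}\label{sec:FD}

We use the orthogonal expansion which underlies the duality method of \cite{LOV,Bernardin}. Let $0<\alpha<1$, $\chi=\alpha(1-\alpha)$, and $e_A=\prod_{z\in A}\chi^{-1/2}(\eta(z)-\alpha)$. Identify a function $\sum_Af(A)e_A$ with the function $f$ on the vertices of $X$. Identify a form, written as $\omega_b=\sum_{A\subset V\setminus b}\omega(b,A)e_A$, with the flow $\omega$. The squared norm of this flow is $\nu_\alpha[\|\omega\|^2]$, and its part on level one is the mean $\nu_\alpha[\omega]$. A direct computation gives
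\[
\partial=\chi^{-1/2}\dd,\qquad\partial^*=\chi^{1/2}\dd^* .
\]
The forms $\partial g$ allowed in \eqref{eq:Sigma} are exactly the elements of the range of $\Pi$. Multiplication by $c$ becomes a symmetric operator on flows which changes $A$ only within distance $r$ of $b$. Norms in this section are those of flows.

\begin{proof}[Proof of Theorem \ref{thm:FD}]
If $\alpha\in\{0,1\}$, then $\Sigma_\alpha$ is the diagonal matrix $(\nu_\alpha[c_b])$. We take $S=\Sigma_\alpha$, $g_\xi=0$, and $\psi_\xi=(c-S)\xi$.

Let $0<\alpha<1$. To meet the hypothesis of Lemma \ref{lem:hodge}, let $G'$ be the graph which joins all pairs at distance at most $3$ in $G$. It remains connected after the removal of two vertices, since a simple path of $G$ can skip over them. A transposition along an edge of $G'$ is a product of at most five transpositions along nearby edges of $G$. So each edge of the configuration graph $X'$ of $G'$ corresponds to a path of length at most five in $X$, and each edge of $X$ is used boundedly often. Summation along these paths is a bounded operator $J$ with $\dd'=J\dd$. Both $J$ and $J^*$ alter $(b,A)$ only within a bounded distance of $b$.

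Extend $\xi$ and $c$ by zero to the new edges, and let $\Pi$ now refer to $G'$. Since $\|\dd'f\|\le C\|\dd f\|$, there is a constant $\kappa'>0$ such that
\begin{equation}\label{eq:coercive}
\kappa'\le\Pi c\Pi\le1\quad\text{on the range of }\Pi .
\end{equation}
The minimum in \eqref{eq:Sigma} is attained at the unique $\omega_*\in\xi+\operatorname{ran}\Pi$ with $\Pi c\,\omega_*=0$, and $\Sigma_\alpha\xi$ is the level-one part of $c\,\omega_*$.

We approximate $\omega_*$ by gradient descent. Put $\omega_0=\xi$. Suppose that $\omega_j$ is a local linear function of $\xi$, and let $\sigma_j$ be the part of $c\,\omega_j$ on the levels $k\ge2$. Its width is bounded independently of $G$ and $\xi$. Let $Y_j,Z_j$ be given by Lemma \ref{lem:hodge} for this width and for $\eps$, and set
\[
\omega_{j+1}=\omega_j-\dd'Y_j\sigma_j .
\]
Then $\omega_j\in\xi+\operatorname{ran}\Pi$ for all $j$. By \eqref{eq:coercive}, the residual $\tau_j=\Pi c\,\omega_j=\Pi\sigma_j$ satisfies
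\[
\|\omega_j-\omega_*\|\le C\|\tau_j\|,\qquad\|\omega_j\|\le C(\|\xi\|+\|\tau_j\|).
\]
Moreover $\tau_{j+1}=(1-\Pi c\Pi)\tau_j+\Pi c\,(\Pi-\dd'Y_j)\sigma_j$. For small $\eps$ it follows that
\[
\|\tau_{j+1}\|\le(1-\kappa')\|\tau_j\|+\eps\|\omega_j\|\le(1-\kappa'/2)\|\tau_j\|+C\eps\|\xi\| .
\]
So $\|\tau_n\|\le C\eps\|\xi\|$ for some $n=n(\eps)$.

By construction $\omega_n=\xi+\partial g_\xi$ on the edges of $G$, where $g_\xi=-\chi^{1/2}\sum_{j<n}Y_j\sigma_j$. Let $S\xi$ be the level-one part of $c\,\omega_n$, and let $\psi_\xi=J^*Z_n\sigma_n$. Then
\[
\|S\xi-\Sigma_\alpha\xi\|\le C\eps\|\xi\|,\qquad
\|\psi_\xi\|\le C\big(\|\tau_n\|+\eps\|\sigma_n\|\big)\le C\eps\|\xi\| .
\]
Since $\sigma_n$ vanishes on the new edges, $\dd^*\psi_\xi=\dd'^*Z_n\sigma_n=\dd'^*\sigma_n=\dd^*\sigma_n$. Applying $\partial^*$ to $c(\xi+\partial g_\xi)=S\xi+\sigma_n$ gives \eqref{eq:FD}. The three maps were built in boundedly many local steps, which gives the last assertion of the theorem. It remains to replace $\eps$ by $\eps/C$.
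\end{proof}

The same expansion gives regularity in the density. On $\Z^d$, smoothness of the diffusion matrix was proved by Bernardin \cite{Bernardin}.

\begin{proposition}\label{prop:analytic}
The map $\alpha\mapsto\Sigma_\alpha$ extends analytically, with norm at most $C$, to a complex neighborhood of $[0,1]$ which does not depend on $G$. In particular $\|\Sigma_\alpha-\Sigma_\beta\|_{\rm op}\le C|\alpha-\beta|$.
\end{proposition}

\begin{proof}
Write $\alpha=\sin^2\vartheta$. In the basis $(1,e_{\{z\}})$, multiplication by $\eta(z)$ is the orthogonal projection onto the vector $(\sin\vartheta,\cos\vartheta)$. Thus the operator $c$ on flows is a $\pi$-periodic trigonometric polynomial $c(\vartheta)$ of bounded degree, and $\kappa\le c(\vartheta)\le1$ for all real $\vartheta$. Its coefficients have norm at most $1$. Hence $\|c(\vartheta)\|_{\rm op}\le2$ and $\operatorname{Re}c(\vartheta)\ge\kappa/2$ in a strip of fixed width around the real axis.

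The projection $\Pi$ of $G$ does not depend on $\vartheta$, and $\Sigma_\alpha$ is the level-one block of $c-c\,\Pi(\Pi c\Pi)^{-1}\Pi c$. This is also true at $\alpha=0,1$, where $c(\vartheta)$ is diagonal. So $\Sigma$ is bounded and analytic in the strip. Multiplication by $(-1)^{|A|}$ commutes with $\Pi$ and conjugates $c(\vartheta)$ to $c(-\vartheta)$, so $\Sigma$ is even in $\vartheta$. An even $\pi$-periodic analytic function of $\vartheta$ is an analytic function of $\cos2\vartheta=1-2\alpha$.
\end{proof}

\section{Scaling limit for the effective network}\label{sec:network}

In this section and the next, Assumption \ref{ass} is in force. Every sequence of nonnegative quadratic forms has a $\Gamma$-convergent subsequence, and the limit is a closed quadratic form \cite[\S2]{KS}. By Proposition \ref{prop:analytic}, $\cE_N^\alpha\le(1+C|\alpha-\beta|)\cE_N^\beta$. So convergence for rational $\alpha$ implies convergence for all $\alpha$. From now on we work along a subsequence where this holds. The limits satisfy
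\begin{equation}\label{eq:compare}
\kappa\cE\le\cE^\alpha\le\cE,\qquad\cE^\alpha\le(1+C|\alpha-\beta|)\cE^\beta .
\end{equation}
If $\phi_N$ is a recovery sequence of $\phi\in\cF$ for $\cE_N^\alpha$, and $u_N\to u$ with bounded energy, then
\begin{equation}\label{eq:polar}
\cE_N^\alpha(\phi_N,u_N)\to\cE^\alpha(\phi,u).
\end{equation}
This follows by applying the lower bound to $\phi_N\pm tu_N$ and letting $t\downarrow0$. The same holds for $\cE_N$.

The matrix $\Sigma_\alpha$ is not diagonal, so $\cE_N^\alpha$ need not be Markovian, and we need an asymptotic calculus for it. Call a sequence $u_N:V_N\to\R$ \emph{admissible} if it is uniformly bounded and has bounded energy, and \emph{null} if in addition $u_N\to0$. Let $\osc_\ell u(x)$ be the oscillation of $u$ on $B(x,\ell)$. Then $\sum_x(\osc_\ell u)^2\le C_\ell\sum_b(\dd u)^2$. As $T_N\to\infty$, it follows that $\osc_\ell u_N$ is null whenever $u_N$ is admissible. Write $(u\xi)_b=u(b^-)\xi_b$. A sequence $\xi_N\in\R^{E_N}$ with bounded norms $\|\xi_N\|_N$ is \emph{tame} if $\|u_N\xi_N\|_N\to0$ for every null sequence $u_N$. Tameness will substitute for absolute continuity of the energy with respect to the volume.

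\begin{lemma}\label{lem:calculus}
Let $u_N$ be admissible, let $\|\xi_N\|_N$ be bounded, and let $F$ be smooth.
\begin{enumerate}
\item[(i)] If $\xi_N$ is tame, or if $\max|\xi_N|\to0$, then $\|\Sigma_\alpha(u_N\xi_N)-u_N\Sigma_\alpha\xi_N\|_N\to0$. In particular $\Sigma_\alpha$ preserves tameness.
\item[(ii)] If $\xi_N$ is tame, then $\langle\xi_N,\dd F(u_N)-F'(u_N)\dd u_N\rangle_N\to0$. Here $u_N$ may be vector-valued.
\item[(iii)] If $\dd u_N$ is tame, then $\cE_N^\alpha(F(u_N))\le\|F'\|_\infty^2\,\cE_N^\alpha(u_N)+o(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Replace $\Sigma_\alpha$ by the matrix $S$ of Theorem \ref{thm:FD}. This bounds the norm in (i) by $C_\ell\|(\osc_\ell u_N)\xi_N\|_N+C\eps$, and the first term tends to zero in both cases. Part (ii) follows from $|\dd F(u)-F'(u)\dd u|\le C(\osc_1u)|\dd u|$.

For (iii), take $L>\|F'\|_\infty$, and put $\xi=\dd u_N$, $v=F'(u_N)$, and $v'=(L^2-v^2)^{1/2}$. The last inequality gives $\|\dd F(u_N)-v\xi\|_N\to0$. By (i),
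\[
\langle v\xi,\Sigma_\alpha v\xi\rangle_N+\langle v'\xi,\Sigma_\alpha v'\xi\rangle_N=L^2\langle\xi,\Sigma_\alpha\xi\rangle_N+o(1),
\]
and the second term on the left is nonnegative.
\end{proof}

For each bounded $\phi\in\cF$ we fix a recovery sequence $\phi_N$ for $\cE_N$, truncated so that $\inf\phi\le\phi_N\le\sup\phi$.

\begin{lemma}\label{lem:recovery}
The sequence $\dd\phi_N$ is tame. For each $\alpha$ there is a recovery sequence $\phi_N^\alpha$ of $\phi$ for $\cE_N^\alpha$ such that $\max|\phi_N^\alpha-\phi_N|\to0$ and, for every admissible $u_N$,
\begin{equation}\label{eq:localenergy}
\|u_N\dd\phi_N^\alpha\|_N\le(1+\kappa^{-1})\|u_N\dd\phi_N\|_N+o(1).
\end{equation}
In particular $\dd\phi_N^\alpha$ is tame.
\end{lemma}

\begin{proof}
\emph{Step 1: tameness of $\dd\phi_N$.} We may assume that $0\le\phi\le1$. Slice $\phi_N$ into the functions $\zeta_N^k=(\phi_N-k/n)_+\wedge(1/n)$, $0\le k<n$, and slice $\phi$ likewise. On each edge the numbers $\dd\zeta_N^k$ have the same sign and add up to $\dd\phi_N$, so $(\dd\phi_N)^2\ge\sum_k(\dd\zeta_N^k)^2$. Strong locality gives $\cE(\phi)=\sum_k\cE(\zeta^k)$. Hence each $\zeta_N^k$ is a recovery sequence, and $\cE_N(\phi_N)-\sum_k\cE_N(\zeta_N^k)\to0$.

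If $u_N$ is null, then $\cE_N(\zeta_N^k,u_N^2\zeta_N^k)\to0$ by \eqref{eq:polar}. Expand by the product rule and sum over $k$:
\[
\|u_N\dd\phi_N\|_N^2\le n^{-1}\|\dd\phi_N\|_N\|\dd(u_N^2)\|_N+o(1).
\]
Since $n$ is arbitrary, $\dd\phi_N$ is tame.

\emph{Step 2: truncation.} Let $\phi_N+w_N$ be any recovery sequence for $\cE_N^\alpha$, so that $w_N\to0$ with bounded energy. Fix $0<a<1$ and $M\geq 1$. Let $\beta(s)$ be $1+M^{-1}\log(|s|/a)$, clipped to $[0,1]$, and let $F_j(s)=\int_0^s\beta^j$ for $j=1,2$. By \eqref{eq:polar}, $\cE_N^\alpha(\phi_N+w_N,F_2(w_N))\to0$. Put $v_N=|w_N|\wedge1$. On the support of $\dd F_2(w_N)$, the null sequence $v_N+\osc_1v_N$ is at least $ae^{-M}$. Since $\Sigma_\alpha\dd\phi_N$ is tame, the contribution of $\phi_N$ vanishes, and so $\cE_N^\alpha(w_N,F_2(w_N))\to0$.

Because $\log|s|$ has bounded mean oscillation, $\iint_{I\times I}|\beta(s)-\beta(s')|\,ds\,ds'\le C|I|^2/M$ for every interval $I$. If $I$ contains the values of $w=w_N$ on two edges $b$ and $e$, this gives
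\[
\big|\dd w(b)\,\dd F_2(w)(e)-\dd F_1(w)(b)\,\dd F_1(w)(e)\big|\le C|I|^2/M .
\]
Replacing $\Sigma_\alpha$ by $S$ again, we find $\limsup\cE_N^\alpha(F_1(w_N))\le C\eps+C_\ell/M$. Let $w_N^a$ be $w_N$ clipped to $[-a,a]$. Then $|\dd(w_N-w_N^a)|\le|\dd F_1(w_N)|$ for every $M$, and hence $\cE_N(w_N-w_N^a)\to0$. Letting $a\downarrow0$ slowly with $N$, we may assume that $\max|w_N|\to0$. Put $\phi_N^\alpha=\phi_N+w_N$.

\emph{Step 3.} If $u_N$ is admissible, then $u_N^2w_N$ is null, and its gradient is $u_N^2\dd w_N+o(1)$ in norm. By \eqref{eq:polar} and both cases of Lemma \ref{lem:calculus}(i),
\[
\big\langle\Sigma_\alpha(u_N\dd\phi_N+u_N\dd w_N),\,u_N\dd w_N\big\rangle_N\to0 .
\]
So $\kappa\|u_N\dd w_N\|_N\le\|u_N\dd\phi_N\|_N+o(1)$, which gives \eqref{eq:localenergy}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hydro}(a)]
By \eqref{eq:compare}, $\cE^\alpha$ is closed and regular with domain $\cF$. Lemma \ref{lem:calculus}(iii), applied to $\phi_N^\alpha$, shows that smooth contractions do not increase $\cE^\alpha(\phi)$ when $\phi$ is bounded. The Markov property follows by approximation.

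Next let $\phi,v\in\cF$ be bounded, with $v\phi=0$. Then $v_N\phi_N^\alpha$ and $v_N^2\phi_N^\alpha$ are null. By \eqref{eq:polar} and Lemma \ref{lem:calculus}(ii),
\[
\big\langle\Sigma_\alpha\dd\phi_N^\alpha,\ v_N^2\,\dd\phi_N^\alpha+2v_N\phi_N^\alpha\,\dd v_N\big\rangle_N\to0 .
\]
The second term vanishes by tameness, so $\|v_N\dd\phi_N^\alpha\|_N\to0$ by Lemma \ref{lem:calculus}(i). Hence $\cE^\alpha(\phi,v^2)=2\lim\langle v_N\Sigma_\alpha\dd\phi_N^\alpha,\dd v_N\rangle_N=0$. By polarization, $\cE^\alpha(\phi,vv')=0$ if also $v'\phi=0$. A function $v$ which vanishes near the support of $\phi$ equals $vv'$ for such a cutoff $v'$, and constants have zero energy. Thus $\cE^\alpha$ is strongly local.

Finally let $\phi\in\cF$, with a recovery sequence $\phi_N$ for $\cE_N$, and put
\[
h_{N,\lambda}(\alpha)=\min_w\big\{\cE_N^\alpha(\phi_N+w)+\lambda\,m_N[w^2]\big\}.
\]
This is a Schur complement. By Proposition \ref{prop:analytic} it extends to a fixed complex neighborhood of $[0,1]$, on which $\operatorname{Re}\Sigma_\alpha\ge\kappa/2$, as an analytic function bounded by $C\cE_N(\phi_N)$. By Montel's theorem, $h_{N,\lambda}\to h_\lambda$ along a subsequence, for all integers $\lambda\geq 1$. A recovery sequence for $\cE_N^\alpha$ shows that $h_\lambda(\alpha)\le\cE^\alpha(\phi)$. The minimizers, with $\lambda\to\infty$ slowly, show that $\sup_\lambda h_\lambda(\alpha)\ge\cE^\alpha(\phi)$. A second use of Montel's theorem proves analyticity.
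\end{proof}

We can now define $\cA$. Let $\Gamma$ and $\Gamma^\alpha$ be the energy measures of $\cE$ and $\cE^\alpha$, normalized so that their total mass is the energy, and take quasi-continuous versions of all functions \cite[\S3.2]{FOT}. By the domination principle \cite{LeJan,Mosco}, an inequality between two regular, strongly local forms with the same domain implies the same inequality between their energy measures. So \eqref{eq:compare} yields
\begin{equation}\label{eq:measures}
\kappa\Gamma(u,u)\le\Gamma^\alpha(u,u)\le\Gamma(u,u),\qquad
|\Gamma^\alpha(u,u)-\Gamma^\beta(u,u)|\le C|\alpha-\beta|\,\Gamma(u,u).
\end{equation}
For a simple Borel function $a:K\to[0,1]$ put $\Gamma^a=\sum_\alpha1_{\{a=\alpha\}}\Gamma^\alpha$. By \eqref{eq:measures} this extends to all Borel $a$ by uniform approximation. Then $\cA(\rho,\phi)$ is the total mass of $\Gamma^\rho(\rho,\phi)$, and $|\cA(\rho,\phi)|^2\le\cE(\rho)\cE(\phi)$.

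Let $(\theta_k)$ be a finite smooth partition of unity on $[0,1]$, with $\theta_k$ supported within distance $\eps$ of $\alpha_k$, and let $\Theta_k'=\theta_k$. The chain rule and \eqref{eq:measures} give
\begin{equation}\label{eq:riemann}
\Big|\cA(\rho,\phi)-\sum_k\cE^{\alpha_k}(\Theta_k(\rho),\phi)\Big|\le C\eps\,\cE(\rho)^{1/2}\cE(\phi)^{1/2}.
\end{equation}

\section{Hydrodynamic limit for the exclusion process}\label{sec:hydro}

For a finite measure $\mu$ on $\{0,1\}^{V_N}$ and a form $\omega$, define
\[
\cD_{xy}(\mu)=\sum_\eta\big(\nabla_{xy}\sqrt\mu\big)(\eta)^2,\qquad
\cD_N(\mu)=\frac{T_N}{|V_N|}\sum_{b\in E_N}\cD_b(\mu),\qquad
I_\mu(\omega)=\frac{T_N}{|V_N|}\,\mu[\partial^*\omega].
\]
The functional $\cD_N$ is convex and homogeneous of degree one. The change of variables $\eta\mapsto\eta^b$ and the Cauchy-Schwarz inequality give
\begin{equation}\label{eq:CS}
|I_\mu(\omega)|^2\le\cD_N(\mu)\,\mu\big[\|\omega\|_N^2\big].
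\end{equation}
Similarly, if $\mu$ is a probability measure, exchanging $x$ and $y$ changes it by at most $\cD_{xy}(\mu)^{1/2}$ in total variation. The law $\mu_t^N$ of $\eta_t$ has entropy between $0$ and $|V_N|\log2$, so the usual bound on entropy production gives
\begin{equation}\label{eq:entropy}
\int_0^\infty\cD_N(\mu_t^N)\,dt\le\frac{\log2}{2\kappa}.
\end{equation}

Call a sequence $\mu_N$ of measures with bounded masses \emph{slow} if $\cD_N(\mu_N)$ is bounded, and $I_{\mu_N}(c\,\partial f_N)\to0$ whenever
\begin{equation}\label{eq:small}
\max_\eta|f_N|=o(|V_N|)\quad\text{and}\quad\max_\eta\|\partial f_N\|_N=O(1).
\end{equation}
For $t>0$ the time average $\mu_N=t^{-1}\int_0^t\mu_s^N\,ds$ is slow, by \eqref{eq:entropy} and the identity $I_{\mu_N}(c\,\partial f)=(\mu_0^N[f]-\mu_t^N[f])/(t|V_N|)$.

Let $\cM=\{\rho:K\to[0,1]\}$, with the weak topology of the measures $\rho m$. It is compact and metrizable, and it contains all limits of the empirical measures $\eta m_N$. A \emph{cylinder function} is $\Psi(\rho)=F(m[\rho\phi^1],\dots,m[\rho\phi^n])$, with $F$ smooth and $\phi^j\in\cF\cap C(K)$. Put $\Psi'(\rho)=\sum_j(\partial_jF)\phi^j$. Its discrete version is $\Psi_N(\eta)=F(m_N[\eta\phi_N^1],\dots,m_N[\eta\phi_N^n])$. Then $\Psi_N(\eta_N)\to\Psi(\rho)$ whenever $\eta_Nm_N\to\rho m$, and
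\begin{equation}\label{eq:cyl}
\max_\eta\|\partial\Psi_N\|_N\le C_\Psi/|V_N| .
\end{equation}

\begin{lemma}\label{lem:tilt}
If $\mu_N$ is slow and $\Psi$ is a cylinder function, then $\Psi_N^2\mu_N$ is slow. If finitely many cylinder functions satisfy $\sum_i\Psi_{i,N}^2=1$, then $\sum_i\cD_N(\Psi_{i,N}^2\mu_N)\le2\cD_N(\mu_N)+o(1)$.
\end{lemma}

\begin{proof}
The bounds on $\cD_N$ follow from the product rule and \eqref{eq:cyl}. Let $h=\Psi_N^2$, and let $f=f_N$ satisfy \eqref{eq:small}. Then $hf$ satisfies \eqref{eq:small} as well. We have $\partial_b(hf)=\bar h_b\partial_bf+\bar f_b\partial_bh$, where a bar denotes the mean of the two values which enter $\partial_b$. Also $|h-\bar h_b|\le|\partial_bh|$ whenever $\dd\eta(b)\ne0$. So \eqref{eq:cyl} gives
\[
I_{h\mu_N}(c\,\partial f)=I_{\mu_N}(c\,\partial(hf))-I_{\mu_N}(c\bar f\,\partial h)+O(1/|V_N|).
\]
The first term tends to zero because $\mu_N$ is slow, and the second by \eqref{eq:CS}, \eqref{eq:small}, and \eqref{eq:cyl}.
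\end{proof}

The main step is to identify the current in a slow sequence. We split the sequence into pieces in which the profile is almost deterministic. In each piece we use Theorem \ref{thm:FD}, together with oscillating test functions in the manner of Murat and Tartar \cite{MT}.

\begin{proposition}\label{prop:current}
Let $\mu_N$ be a slow sequence of probability measures, under which $\eta m_N$ converges in law to a measure $Q$ on $\cM$. Then $Q[\cE(\rho)]<\infty$, and for every $\phi\in\cF\cap C(K)$,
\[
I_{\mu_N}(c\,\dd\phi_N)\to Q[\cA(\rho,\phi)] .
\]
\end{proposition}

\begin{proof}
Let $M=2\sup_N\cD_N(\mu_N)$.

\emph{Step 1: splitting.} For $n\ge1$ choose finitely many cylinder functions $\Psi_i$ with $\sum_i\Psi_{i,N}^2=1$, whose supports in $\cM$ have diameter at most $1/n$. Let $p_i=Q[\Psi_i^2]$. By \eqref{eq:CS}, indices with $p_i=0$ contribute nothing in the limit, and we drop them. Let $\mu_N^i$ be $\Psi_{i,N}^2\mu_N$, normalized to mass one. By Lemma \ref{lem:tilt} it is slow, and
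\begin{equation}\label{eq:pieces}
\limsup_N\sum_ip_i\cD_N(\mu_N^i)\le M .
\end{equation}
The profile $\rho_N^i(x)=\mu_N^i[\eta(x)]$ satisfies $\cE_N(\rho_N^i)\le\cD_N(\mu_N^i)$, so it is admissible. It converges weakly to $\rho^i=Q[\Psi_i^2\rho]/p_i$. By Assumption \ref{ass}, $\rho_N^i\to\rho^i$ and $\sum_ip_i\cE(\rho^i)\le M$.

Give the pair $(\rho,i)$ the law $\Psi_i(\rho)^2Q(d\rho)$, so that $\rho^i$ is the conditional mean of $\rho$ given $i$. Then
\[
\gamma_n:=\mathbb{E}\|\rho-\rho^i\|_{L^2(m)}^2=Q\big[m[\rho^2]\big]-\sum_ip_i\,m[(\rho^i)^2]\longrightarrow0\qquad(n\to\infty).
\]
Indeed, for an orthogonal projection $P$ of finite rank we have $\gamma_n\le\mathbb{E}\|P(\rho-\rho^i)\|^2+\mathbb{E}\|(1-P)\rho\|^2$, and $P$ is uniformly continuous on $\cM$. Lower semicontinuity now gives $Q[\cE(\rho)]\le M$. For smooth $\Theta$, the functions $\sum_ip_i\Theta(\rho^i)$ are bounded in $\cF$ and converge in $L^2(m)$ to $Q[\Theta(\rho)]$. Hence
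\begin{equation}\label{eq:refine}
\sum_ip_i\,\cE^\alpha(\Theta(\rho^i),\phi)\to Q\big[\cE^\alpha(\Theta(\rho),\phi)\big]\qquad(n\to\infty).
\end{equation}

\emph{Step 2: two-blocks estimate.} Choose a neighbor $x'$ of each vertex $x$, and put $a_N(x)=\mu_N[\eta(x)\eta(x')]$. We claim that
\begin{equation}\label{eq:twoblocks}
\limsup_Nm_N[a_N]\le Q\big[m[\rho^2]\big].
\end{equation}
Fix $s>0$, and let $k=k_{sT_N}$ be the symmetric Markov kernel of Lemma \ref{lem:MPL}. Since $k(x,x)=\sup_hh(x)^2/(\sum h^2+sT_N\sum(\dd h)^2)$, inequality \eqref{eq:point} shows that $\max_{x,y}k(x,y)=\max_xk(x,x)\to0$. For $y\ne x,x'$, two exchanges show that $\mu_N[\eta(x)\eta(y)]$ differs from $a_N(x)$ by at most $\cD_{xy}^{1/2}+\cD_{xx'}^{1/2}$. Average over $x$ and $y$ with weight $m_N(x)k(x,y)$, and apply Lemma \ref{lem:MPL} to $\sqrt{\mu_N}$:
\[
m_N[a_N]\le\mu_N\big[m_N[\eta\,k\eta]\big]+(sM)^{1/2}+o(1).
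\]
Suppose that $\eta_Nm_N\to\rho m$. The functions $u_N=k\eta_N$ satisfy $m_N[u_N^2]+s\cE_N(u_N)=m_N[\eta_Nu_N]$, so they are admissible. Any limit point $u$ satisfies $m[u^2]\le m[\rho u]$, which implies $m[\rho u]\le m[\rho^2]$. Thus $\limsup m_N[\eta_N\,k\eta_N]\le m[\rho^2]$. Skorokhod's representation and Fatou's lemma, followed by $s\downarrow0$, prove \eqref{eq:twoblocks}.

\emph{Step 3: local equilibrium.} Fix $\ell\ge1$. Let $v_N^i(x)$ be the total variation distance between the marginals of $\mu_N^i$ and $\nu_{\rho_N^i(x)}$ on $B(x,\ell)$. We claim that for every tame sequence $\xi_N$,
\begin{equation}\label{eq:LE}
\lim_{n\to\infty}\limsup_N\sum_ip_i\langle\xi_N,v_N^i\xi_N\rangle_N=0 .
\end{equation}
For $L\geq\ell$ put
\[
\delta_N^i(x)=\mu_N^i[\eta(x)\eta(x')]-\rho_N^i(x)^2,\qquad
e_N^i(x)=1\wedge\Big(\sum_{b\subset B(x,L)}\cD_b(\mu_N^i)\Big)^{1/2}.
\]
The sequence $e_N^i$ is null. The marginal of $\mu_N^i$ on $B(x,L)$ is within $C_Le_N^i(x)$ of its symmetrization, and this ball has at least $L$ sites when $N$ is large. The first $j$ of $L$ exchangeable variables are within $j^2/L$ of a mixture of i.i.d.\ variables \cite{DF}. So on $B(x,\ell)$, the measure $\mu_N^i$ is within
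\[
\mathrm{err}=C_\ell/L+C_Le_N^i(x)
\]
of a mixture $\int\nu_a\,\lambda(da)$. The mean and the variance of $\lambda$ equal $\rho_N^i(x)$ and $\delta_N^i(x)$, up to $O(\mathrm{err})$. By Taylor's formula in $a$,
\begin{equation}\label{eq:definetti}
\delta_N^i\ge-C\,\mathrm{err},\qquad v_N^i\le C_\ell\big(|\delta_N^i|+\mathrm{err}\big).
\end{equation}

Put $u_N=\sum_ip_i|\delta_N^i|\le1$. Since $L$ is arbitrary, \eqref{eq:twoblocks} and the first inequality in \eqref{eq:definetti} give $\limsup_Nm_N[u_N]\le\gamma_n$. If $x\sim y$, then boundedly many nearby exchanges take $\{x,x'\}$ to $\{y,y'\}$. So $\cE_N(\delta_N^i)\le C\cD_N(\mu_N^i)$, and by \eqref{eq:pieces}, $\limsup_N\cE_N(u_N)\le CM$ for every $n$. It follows that
\[
\lim_{n\to\infty}\limsup_N\|u_N\xi_N\|_N=0,
\]
since otherwise a diagonal choice would produce a null sequence which contradicts tameness. The second inequality in \eqref{eq:definetti} now gives \eqref{eq:LE}.

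\emph{Step 4: replacement of the current.} Fix $\eps>0$. For each $\alpha\in[0,1]$ take the maps of Theorem \ref{thm:FD}, with range $\ell(\alpha)$. By locality,
\begin{equation}\label{eq:psi}
\mu_N^i\big[\|\psi_\xi\|_N^2\big]\le\eps^2\|\xi\|_N^2+C_\alpha\big\langle\xi,(v_N^i+|\rho_N^i-\alpha|)\xi\big\rangle_N ,
\end{equation}
provided that $v_N^i$ is defined with $\ell\ge3\ell(\alpha)$. Here $C_\alpha$ depends on $\alpha$ and $\eps$. Cover $[0,1]$ by finitely many of the intervals $\{\beta:|\beta-\alpha|<\eps\wedge(\eps^2/C_\alpha)\}$, so that no point lies in more than two of them. Call them $O_k$, with centers $\alpha_k$ and maps $S^k,g^k,\psi^k$. Let $\ell=3\max_k\ell(\alpha_k)$. Take a smooth partition of unity $\theta_k=\Theta_k'$ subordinate to this cover. None of these choices depends on $n$ or $N$.

Fix $i$, and abbreviate $\rho_N=\rho_N^i$ and $I=I_{\mu_N^i}$. Put
\[
\tilde\phi_N=\sum_k\theta_k(\rho_N)\phi_N^{\alpha_k},\qquad\xi^k=\theta_k(\rho_N)\,\dd\phi_N^{\alpha_k}.
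\]
By Lemma \ref{lem:recovery},
\[
\max|\tilde\phi_N-\phi_N|\to0,\qquad
\Big\|\dd\tilde\phi_N-\sum_k\xi^k\Big\|_N\to0,\qquad
\sum_k\|\xi^k\|_N^2\le C\cE(\phi)+o(1).
\]
Choose $a>0$ smaller than the distance from $\operatorname{supp}\theta_k$ to $[0,1]\setminus O_k$, for every $k$. Redefine $\xi^k_b$ to be zero where $\osc_\ell\rho_N(b^-)>a$. By tameness this changes $\xi^k$ by $o(1)$ in norm. Now the form
\[
\omega^k=S^k\xi^k-\theta_k(\rho_N)\Sigma_{\alpha_k}\dd\phi_N^{\alpha_k}+\psi^k_{\xi^k}
\]
is supported on the edges with $\rho_N(b^-)\in O_k$. At most two of these forms are nonzero on any edge. Lemma \ref{lem:calculus}(i) and \eqref{eq:psi} therefore give
\begin{equation}\label{eq:remainder}
\mu_N^i\Big[\big\|\textstyle\sum_k\omega^k\big\|_N^2\Big]\le C\eps^2\cE(\phi)+C_\eps\displaystyle\sum_k\langle\dd\phi_N^{\alpha_k},v_N^i\,\dd\phi_N^{\alpha_k}\rangle_N+o(1).
\end{equation}

The function $\sum_x(\tilde\phi_N-\phi_N)(x)\eta(x)$ satisfies \eqref{eq:small}. So does $g^k_{\xi^k}$, because
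\[
|g^k_\xi|\le C_\eps\sum_b|\xi_b|\le C_\eps|V_N|T_N^{-1/2}\|\xi\|_N,\qquad
\|\partial g^k_\xi\|_N\le C_\eps\|\xi\|_N .
\]
We use in turn the slowness of $\mu_N^i$, the identity \eqref{eq:FD}, and the fact that $I(\xi)=\langle\xi,\dd\rho_N\rangle_N$ for constant $\xi$. This gives
\[
I(c\,\dd\phi_N)=\sum_kI(c\xi^k)+o(1)
=\sum_k\big\langle\Sigma_{\alpha_k}\dd\phi_N^{\alpha_k},\theta_k(\rho_N)\dd\rho_N\big\rangle_N+I\Big(\sum_k\omega^k\Big)+o(1).
\]
By Lemma \ref{lem:calculus}(ii) and \eqref{eq:polar}, the $k$th scalar product tends to $\cE^{\alpha_k}(\Theta_k(\rho^i),\phi)$.

Now average over $i$. By \eqref{eq:CS}, \eqref{eq:pieces}, \eqref{eq:remainder}, and \eqref{eq:LE},
\[
\limsup_{n\to\infty}\limsup_N\Big|I_{\mu_N}(c\,\dd\phi_N)-\sum_{i,k}p_i\,\cE^{\alpha_k}(\Theta_k(\rho^i),\phi)\Big|\le C\eps\,(M\cE(\phi))^{1/2}.
\]
Apply \eqref{eq:refine} and \eqref{eq:riemann}, and let $\eps\downarrow0$.
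\end{proof}

Call a weakly continuous family $(Q_t)_{t\ge0}$ of probability measures on $\cM$ a \emph{statistical solution} if, for all $t$ and all cylinder functions $\Psi$,
\begin{equation}\label{eq:stat}
\int_0^tQ_s[\cE(\rho)]\,ds<\infty,\qquad
Q_t[\Psi]=Q_0[\Psi]-\int_0^tQ_s\big[\cA(\rho,\Psi'(\rho))\big]\,ds .
\end{equation}
By density, \eqref{eq:stat} then holds with arbitrary $\phi^j\in\cF$ in the definition of $\Psi$. Solutions of \eqref{eq:PDE} are the same as statistical solutions made of point masses. The next lemma is the classical $L^1$ argument for quasilinear equations with Lipschitz coefficients.

\begin{lemma}\label{lem:unique}
Any two statistical solutions satisfy $(Q_t\otimes Q'_t)\big[m[|\rho-\rho'|]\big]\le(Q_0\otimes Q'_0)\big[m[|\rho-\rho'|]\big]$.
\end{lemma}

\begin{proof}
By the product rule and polynomial approximation, $Q_t\otimes Q_t'$ satisfies the analog of \eqref{eq:stat} for $C^1$ functions of finitely many linear coordinates of $(\rho,\rho')$. Choose an orthonormal basis of $L^2(m)$ in which each element lies in a spectral subspace of $\cE$ for some interval $[j,j+1)$. The projections $P_n$ onto its first $n$ elements are then uniformly bounded on $\cF$.

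Let $H(s)=(s^2+\delta^2)^{1/2}$ and $w=\rho-\rho'$, and use the test function $m[H(P_nw)]$. Its derivative $P_nH'(P_nw)$ is bounded in $\cF$ by a multiple of the norm of $w$, and converges weakly in $\cF$ to $H'(w)$. Let $n\to\infty$. By dominated convergence, the time derivative of the mean of $m[H(w)]$ is the mean of
\[
\cA(\rho',H'(w))-\cA(\rho,H'(w))=-\int H''(w)\,d\Gamma^\rho(w,w)-\int H''(w)\,d(\Gamma^\rho-\Gamma^{\rho'})(\rho',w).
\]
By \eqref{eq:measures} and Young's inequality, this is at most $C\int H''(w)w^2\,d\Gamma(\rho',\rho')\le C\delta\,\cE(\rho')$. Integrate in time and let $\delta\downarrow0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hydro}(b)]
By \eqref{eq:CS}, \eqref{eq:entropy}, and \eqref{eq:cyl}, every cylinder function satisfies
\[
|\mu_t^N[\Psi_N]-\mu_s^N[\Psi_N]|\le C_\Psi|t-s|^{1/2}.
\]
So any subsequence has a further subsequence along which, for all $t$, the law of $\eta_tm_N$ converges to some $Q_t$, which is continuous in $t$.

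Fix $t>0$, and let $\mu_N$ be the time average of the laws over $[0,t]$. Taylor's formula gives
\[
\mu_t^N[\Psi_N]-\mu_0^N[\Psi_N]=t\,T_N\,\mu_N[\cL\Psi_N]
=-t\sum_jI_{(\partial_jF)_N\mu_N}(c\,\dd\phi_N^j)+O(1/|V_N|),
\]
where $I$ is extended linearly to signed measures. Each $\partial_jF$ is a difference of squares of positive cylinder functions. Lemma \ref{lem:tilt} and Proposition \ref{prop:current} therefore show that $(Q_t)$ is a statistical solution.

Since $Q_0$ is a point mass, Lemma \ref{lem:unique} with $Q'=Q$ shows that each $Q_t$ is a point mass. These points form a solution of \eqref{eq:PDE}. The same lemma shows that this solution is unique, so it was not necessary to pass to a further subsequence.
\end{proof}

\section{Hydrodynamic limit on fractals and percolation clusters}\label{sec:examples}

What remains concerns one particle only.

\begin{proof}[Proof of Proposition \ref{prop:res}]
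Dirichlet's principle gives $|u(x)-u(y)|^2\le\cE_N(u)R_{\rm eff}(x,y)/R_N$. By the Arzel\`a-Ascoli argument, admissible sequences are relatively compact. Moreover, if $u_N\to u$ with bounded energy, then $u$ is continuous and the convergence is uniform.

Any $\Gamma$-limit $\cE$ is closed and Markovian, so its domain is a subalgebra of $C(K)$ containing the constants. The equilibrium potentials between two vertices with distinct limits have bounded energy, by the lower bound on $R_{\rm eff}$. Hence the domain separates points, and $\cE$ is regular.

Finally let $u,v\in\cF$ have disjoint supports. Subtract from their recovery sequences the truncations to $[-a_N,a_N]$, where $a_N\downarrow0$ slowly. This gives recovery sequences which are supported in the supports of $u$ and $v$. The edges have length $o(1)$ in $K$, so $\cE_N(u_N,v_N)=0$ for large $N$. Thus $\cE(u,v)=0$. As constants have zero energy, $\cE$ is strongly local.
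\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:examples}(a)]
We use standard facts about $SG$ from \cite{Kigami}. The sets $V_j$ increase, $V_0$ consists of the three corners, and $G_{n+j}$ is a union of $3^j$ translates of $G_n$, called cells, which meet only in $V_j$. We may replace $T_N/|V_N|$ by the asymptotically equal number $\frac23(5/3)^N$. The hypothesis of Proposition \ref{prop:res} holds for the resistance metric, and $\cE_N$ converges to $\cE(\phi)=\sup_j\cE_j(\phi)$. Null sequences converge uniformly to zero, so every admissible sequence has a tame gradient. It suffices to show that $\cE_N^\alpha$ $\Gamma$-converges to a multiple $D(\alpha)\cE$.

For $p:V_j\to\R$, let $\cQ_{N,j}(p)$ be the minimum of $\cE_N^\alpha$ over the extensions of $p$. Let $\cQ_{N,j}^L(p)$ be the minimum over those extensions which are constant on the balls of radius $L$ around the points of $V_j$. Write $\cQ_N=\cQ_{N,0}$, so that $\kappa\cE_0\le\cQ_N\le\cE_0$. We claim that for fixed $j$ and $L$,
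\begin{equation}\label{eq:flat}
\cQ_{N,j}^L=(1+o(1))\cQ_{N,j}\qquad(N\to\infty).
\end{equation}
These are quadratic forms on a fixed finite-dimensional space, so we may fix $p$. Choose a smooth $F$ with $|F'|\le1+\eps$ which is identically equal to $a$ near each value $a$ of $p$. Compose $F$ with the minimizer for $\cQ_{N,j}(p)$. By equicontinuity the result is a competitor for $\cQ_{N,j}^L(p)$ when $N$ is large, and Lemma \ref{lem:calculus}(iii) gives \eqref{eq:flat}.

For a form $\cQ$ on $V_0$, let $\cQ^{(j)}$ be $(5/3)^j$ times the sum of its copies on the $3^j$ cells. Take $S$ from Theorem \ref{thm:FD}, and take $L$ large compared with $\ell+r$. Suppose that $\phi:V_{n+j}\to\R$ is constant on the balls of radius $L$ around $V_j$. By locality and homogeneity, $\langle\dd\phi,S\dd\phi\rangle$ is then exactly the sum over the cells of the same expression computed in $G_n$. Hence $\cQ^L_{n+j,j}=(1+O(\eps))(\cQ^L_{n,0})^{(j)}$ for large $n$, uniformly in $j$. With \eqref{eq:flat} we obtain, as $n\to\infty$,
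\begin{align}
\cQ_{n+j,j}&\le(1+o(1))\,\cQ_n^{(j)}\quad\text{uniformly in }j,\label{eq:upper}\\
\cQ_{n+j,j}&=(1+o(1))\,\cQ_n^{(j)}\quad\text{for each fixed }j.\label{eq:equal}
\end{align}

Let $\cR\cQ$ be the trace of $\cQ^{(1)}$ on $V_0$. This is the usual renormalization map, cf.\ \cite{KK}. It is continuous, monotone, and homogeneous, and it fixes $\cE_0$. By \eqref{eq:equal}, the compact set $\mathcal K$ of limit points of $(\cQ_n)$ satisfies $\cR\mathcal K=\mathcal K$. By Lemma \ref{lem:calculus}(iii) its elements are Markovian, so each is equivalent to a star with resistances $r_1,r_2,r_3\ge0$. The $\Delta$-Y transformation shows that $\cR$ acts by
\[
r_1\mapsto\frac35\Big(\frac32r_1+\frac{r_2r_3}{2(r_1+r_2+r_3)}\Big),
\]
and cyclically. It multiplies $r_1-r_2$ by $\frac35\big(\frac32-\frac{r_3}{2(r_1+r_2+r_3)}\big)$, which lies in $[\frac35,\frac9{10}]$. So the maximum of $|r_i-r_{i'}|$ over $\mathcal K$ is zero, and $\mathcal K$ consists of multiples of $\cE_0$.

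If $D\cE_0\in\mathcal K$, then \eqref{eq:upper} gives $\limsup\cQ_N\le D\cE_0$. Hence $\mathcal K$ is a single point $D\cE_0$, and by \eqref{eq:equal}, $\cQ_{N,j}\to D\cE_j$ for every $j$. If $u_N\to u$ with bounded energy, the convergence is uniform, so $\liminf\cE_N^\alpha(u_N)\ge D\sup_j\cE_j(u)$. For $u\in\cF$, the minimizers for $\cQ_{N,j}(u|_{V_j})$, with $j\to\infty$ slowly, form a recovery sequence. Thus $\cE_N^\alpha$ $\Gamma$-converges to $D\cE$, and Theorem \ref{thm:hydro} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:examples}(b)]
We use two known facts. First, the diffusion matrix of the simple random walk on $\cC$ is positive definite \cite{BB}. Second, the weak Poincar\'e inequality of \cite{Barlow} and the distance estimates of \cite{AP} give the following. Almost surely, for every Euclidean ball $B$ with rational center and rational radius $\delta$, for all large $N$ and all $u$,
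\[
\min_a\sum_{x\in\cC\cap NB}(u(x)-a)^2\le C(\delta N)^2\sum_{b\subset\cC\cap NB^*}\dd u(b)^2 ,
\]
where $B^*$ is the concentric ball of radius $C\delta$, and $C$ depends on the percolation model. Together with the ergodic theorem, this has three consequences. The graph $G_N$ eventually agrees with $\cC$ on $NK'$, for each compact $K'\subset(-1,1)^d$. The measures $m_N$ converge to normalized Lebesgue measure $m$. Admissible sequences are relatively compact.

The rest is the standard corrector argument. Let $S$ be either the identity, or the symmetric part of the matrix in Theorem \ref{thm:FD} for rational $\alpha$ and rational $\eps<\kappa/2$. Its local rule defines a stationary operator of finite range on the edges of $\cC$, with $\kappa/2\le S\le2$. For $1\le i\le d$, minimize the mean of $\xi\cdot S\xi$ per vertex of $\cC$ over the $L^2$ closure of the stationary fields $\dd(x_i+\chi_i)$, with $\chi_i$ bounded and stationary. Call the minimizer $\xi^i$. Then $S\xi^i$ is divergence-free. The mean $D^S_{ij}$ of $\xi^i\cdot S\xi^j$ is deterministic, and equals the mean of $\dd x_i\cdot S\xi^j$. The matrix $D^S$ is positive definite, by comparison with the case of the identity.

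For smooth $\phi$ consider the functions $\phi(x/N)+N^{-1}\sum_i\partial_i\phi(x/N)\chi_i(x)$, with nearly optimal $\chi_i$. By the ergodic theorem, the energies $\langle\dd\,\cdot,S\dd\,\cdot\rangle_N$ of these functions have a limit as close as we like to $m[\operatorname{grad}\phi\cdot D^S\operatorname{grad}\phi]$. The boundary layer is negligible, since the gradients are $O(1/N)$. Smooth functions are dense in $H^1(K)$, so this gives recovery sequences once we have the lower bound.

For the lower bound let $u_N\to u$ with bounded energy. Let $h$ be a smooth vector field with compact support in $(-1,1)^d$, and put $\zeta_N=N^{-1}\sum_ih_i(\cdot/N)\xi^i$. Then $S\zeta_N=N^{-1}\sum_ih_i(\cdot/N)S\xi^i+o(1)$ in norm. Summation by parts and the ergodic theorem give
\[
\langle\dd u_N,S\dd u_N\rangle_N\ge2\langle\dd u_N,S\zeta_N\rangle_N-\langle\zeta_N,S\zeta_N\rangle_N
\longrightarrow-2m[u\operatorname{div}(D^Sh)]-m[h\cdot D^Sh].
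\]
Take the supremum over $h$. This proves $\Gamma$-convergence to $m[\operatorname{grad}u\cdot D^S\operatorname{grad}u]$, with domain $H^1(K)$.

The case of the identity verifies Assumption \ref{ass}. In the other case let $\eps\downarrow0$. Since $\|S-\Sigma_\alpha\|_{\rm op}\le\eps$, the matrices $D^S$ converge to some $D(\alpha)$, and $\cE_N^\alpha$ $\Gamma$-converges to $m[\operatorname{grad}u\cdot D(\alpha)\operatorname{grad}u]$. By Proposition \ref{prop:analytic} this extends to all $\alpha$, and Theorem \ref{thm:hydro} completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AP} P. Antal and A. Pisztora, \emph{On the chemical distance for supercritical Bernoulli percolation}, Ann. Probab. \textbf{24} (1996).

\bibitem{BS1} K. Bannai and M. Sasada, \emph{Varadhan's decomposition of shift-invariant closed $L^2$-forms for large scale interacting systems on the Euclidean lattice}, arXiv:2111.08934.

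\bibitem{BS2} K. Bannai and M. Sasada, \emph{Varadhan's decomposition of shift-invariant closed uniform forms for large scale interacting systems on general crystal lattices}, arXiv:2208.14917.

\bibitem{Barlow} M. T. Barlow, \emph{Random walks on supercritical percolation clusters}, Ann. Probab. \textbf{32} (2004).

\bibitem{BCK} M. T. Barlow, T. Coulhon, and T. Kumagai, \emph{Characterization of sub-Gaussian heat kernel estimates on strongly recurrent graphs}, Comm. Pure Appl. Math. \textbf{58} (2005).

\bibitem{BB} N. Berger and M. Biskup, \emph{Quenched invariance principle for simple random walk on percolation clusters}, Probab. Theory Related Fields \textbf{137} (2007).

\bibitem{Bernardin} C. Bernardin, \emph{Regularity of the diffusion coefficient for lattice gas reversible under Bernoulli measures}, Stochastic Process. Appl. \textbf{101} (2002).

\bibitem{CLR} P. Caputo, T. M. Liggett, and T. Richthammer, \emph{Proof of Aldous' spectral gap conjecture}, J. Amer. Math. Soc. \textbf{23} (2010).

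\bibitem{Chen} J. P. Chen, \emph{The moving particle lemma for the exclusion process on a weighted graph}, Electron. Commun. Probab. \textbf{22} (2017); arXiv:1606.01577.

\bibitem{CG} J. P. Chen and P. Gon\c{c}alves, \emph{Asymptotic behavior of density in the boundary-driven exclusion process on the Sierpinski gasket}, Math. Phys. Anal. Geom. \textbf{24} (2021).

\bibitem{DF} P. Diaconis and D. Freedman, \emph{Finite exchangeable sequences}, Ann. Probab. \textbf{8} (1980).

\bibitem{Fag08} A. Faggionato, \emph{Random walks and exclusion processes among random conductances on random infinite clusters: homogenization and hydrodynamic limit}, Electron. J. Probab. \textbf{13} (2008).

\bibitem{Fag10} A. Faggionato, \emph{Hydrodynamic limit of zero range processes among random conductances on the supercritical percolation cluster}, Electron. J. Probab. \textbf{15} (2010).

\bibitem{FM} A. Faggionato and F. Martinelli, \emph{Hydrodynamic limit of a disordered lattice gas}, Probab. Theory Related Fields \textbf{127} (2003).

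\bibitem{FOT} M. Fukushima, Y. Oshima, and M. Takeda, \emph{Dirichlet forms and symmetric Markov processes}, 2nd ed., de Gruyter, 2011.

\bibitem{FGW} T. Funaki, C. Gu, and H. Wang, \emph{Quantitative homogenization and hydrodynamic limit of non-gradient exclusion process}, arXiv:2404.12234.

\bibitem{FUY} T. Funaki, K. Uchiyama, and H.-T. Yau, \emph{Hydrodynamic limit for lattice gas reversible under Bernoulli measures}, in Nonlinear stochastic PDEs, IMA Vol. Math. Appl. \textbf{77}, Springer, 1996.

\bibitem{Jara} M. Jara, \emph{Hydrodynamic limit for a zero-range process in the Sierpinski gasket}, Comm. Math. Phys. \textbf{288} (2009).

\bibitem{Kigami} J. Kigami, \emph{Analysis on fractals}, Cambridge University Press, 2001.

\bibitem{KL} C. Kipnis and C. Landim, \emph{Scaling limits of interacting particle systems}, Springer, 1999.

\bibitem{KK} T. Kumagai and S. Kusuoka, \emph{Homogenization on nested fractals}, Probab. Theory Related Fields \textbf{104} (1996).

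\bibitem{Kusuoka} S. Kusuoka, \emph{Dirichlet forms on fractals and products of random matrices}, Publ. Res. Inst. Math. Sci. \textbf{25} (1989).

\bibitem{KS} K. Kuwae and T. Shioya, \emph{Convergence of spectral structures: a functional analytic theory and its applications to spectral geometry}, Comm. Anal. Geom. \textbf{11} (2003).

\bibitem{LOV} C. Landim, S. Olla, and S. R. S. Varadhan, \emph{Symmetric simple exclusion process: regularity of the self-diffusion coefficient}, Comm. Math. Phys. \textbf{224} (2001).

\bibitem{LeJan} Y. Le Jan, \emph{Mesures associ\'ees \`a une forme de Dirichlet. Applications}, Bull. Soc. Math. France \textbf{106} (1978).

\bibitem{vMT} P. van Meurs and K. Tsunoda, \emph{Hydrodynamic limit for Glauber-Kawasaki dynamics on the Sierpi\'nski gasket}, arXiv:2602.19059.

\bibitem{Mosco} U. Mosco, \emph{Composite media and asymptotic Dirichlet forms}, J. Funct. Anal. \textbf{123} (1994).

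\bibitem{MT} F. Murat and L. Tartar, \emph{H-convergence}, in Topics in the mathematical modelling of composite materials, Birkh\"auser, 1997.

\bibitem{Quastel92} J. Quastel, \emph{Diffusion of color in the simple exclusion process}, Comm. Pure Appl. Math. \textbf{45} (1992).

\bibitem{Quastel06} J. Quastel, \emph{Bulk diffusion in a system with site disorder}, Ann. Probab. \textbf{34} (2006).

\bibitem{Spohn} H. Spohn, \emph{Large scale dynamics of interacting particles}, Springer, 1991.

\bibitem{Varadhan} S. R. S. Varadhan, \emph{Nonlinear diffusion limit for a system with nearest neighbor interactions II}, in Asymptotic problems in probability theory: stochastic models and diffusions on fractals, Pitman Res. Notes Math. Ser. \textbf{283}, 1993.

\bibitem{VY} S. R. S. Varadhan and H.-T. Yau, \emph{Diffusive limit of lattice gas with mixing conditions}, Asian J. Math. \textbf{1} (1997).

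\end{thebibliography}

\end{document}
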